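# Derivation of the Maxwell–Schrödinger and Maxwell–Gross–Pitaevskii Equations from the Pauli–Fierz Hamiltonian in the Thermodynamic Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study charged bosons in a neutralizing background, coupled to the quantized electromagnetic field. The particles repel each other through the unregularized Coulomb force and, optionally, through a short-range potential in the Gross–Pitaevskii scaling, which may have a hard core. We prove that at high density the dynamics follows every regular solution of the Maxwell–Schrödinger equations, or of their Gross–Pitaevskii version. At given density the error does not depend on the volume, so the thermodynamic limit can be taken first. The ultraviolet cutoff can be removed as the density grows. The approximation is local, and this cannot be improved in general: in the Coulomb gas without transverse field, a perfect condensate loses Bose–Einstein condensation immediately in the thermodynamic limit, at every density. The proof uses a counting functional that is insensitive to long-wavelength fluctuations of the phase.

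**MSC class:** 35Q40, 35Q55, 81V10, 82C10

## 1. Setting of the problem

A charged superfluid is usually described by one macroscopic wave function coupled to a classical electromagnetic field [10]. Microscopically it consists of particles and photons. Leopold and Pickl [14] connected the two descriptions for $N$ bosons of charge $N^{-1/2}$ in a region of size one. That scaling ties the charge to the total particle number. It does not cover bulk matter, where a sample can be enlarged while density and charge stay fixed. Here we derive the classical equations with an error that does not depend on the size of the sample.

Let $\mathbb T=\mathbb R^3/L\mathbb Z^3$ with $L\in\mathbb N$. We write $M=L^3$ for the volume and $\rho=N/M$ for the density. States belong to $L^2(\mathbb T^N)\otimes\mathcal F$, where $\mathcal F$ is the Fock space of photons with momenta $k\in\frac{2\pi}{L}\mathbb Z^3\setminus\{0\}$ and real transverse polarization vectors $\epsilon_1(k),\epsilon_2(k)$. The fields are
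$$\hat A(x)=\sum_{k,\lambda}\frac{\epsilon_\lambda(k)}{\sqrt{2M|k|}}\big(e^{ikx}a(k,\lambda)+\text{h.c.}\big),\qquad \hat E(x)=\sum_{k,\lambda}\sqrt{\frac{|k|}{2M}}\,\epsilon_\lambda(k)\big(ie^{ikx}a(k,\lambda)+\text{h.c.}\big),$$
and $H_f=\sum_{k,\lambda}|k|a^*(k,\lambda)a(k,\lambda)$. Fix $e>0$ and put
$$\mathbb A=\rho^{-1/2}\kappa*\hat A,\qquad D_j=\nabla_j-ie\mathbb A(x_j),\qquad V_\rho(x)=\rho^2V(\rho x).$$
The Pauli–Fierz Hamiltonian is
$$H=-\sum_{j=1}^ND_j^2+\sum_{j<k}\Big(V_\rho+\frac{e^2}{\rho}G\Big)(x_j-x_k)+H_f. \tag{1.1}$$
Here $G$ is the periodic Coulomb potential, $-\Delta G=\delta-M^{-1}$ and $\int G=0$. All couplings depend on $N$ only through $\rho$. Our assumptions are:

**(A1)** $V\ge0$ is radial and vanishes for $|x|>R_0$. It may equal $+\infty$ on a ball around the origin and is bounded elsewhere. The case $V=0$ is allowed.

**(A2)** $\kappa(x)=\Lambda^3\kappa_1(\Lambda x)$ with $\Lambda\ge1$, where $\kappa_1$ is a real radial Schwartz function with compactly supported Fourier transform.

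The quadratic form $\mathfrak h$ of (1.1) is closed and bounded below on
$$\mathcal Q=\{\Psi:\ \nabla_j\Psi,\ H_f^{1/2}\Psi,\ V_\rho(x_j-x_k)^{1/2}\Psi\in L^2\}.$$
It defines $H$ as a self-adjoint operator in the closure of $\mathcal Q$. We study $\Psi_t=e^{-itH}\Psi_0$ for normalized, permutation symmetric $\Psi_0\in\mathcal Q$.

Let $f_0$ be the radial solution of $(-\Delta+\frac12V)f_0=0$ that vanishes on the hard core and tends to $1$ at infinity. It is Lipschitz and nondecreasing, and it equals $1-\mathfrak a/|x|$ for $|x|\ge R_0$. The number $\mathfrak a$ is the scattering length. The effective equations are
$$\begin{cases}i\partial_t\varphi=h\varphi,\qquad h=-D_A^2+8\pi\mathfrak a\,n+e^2\Phi,\\ \partial_tA=-E,\qquad \partial_tE=-\Delta A-e\,\mathbb P(\kappa_c*\boldsymbol j),\qquad A=\mathbb PA,\end{cases} \tag{1.2}$$
where $\mathbb P$ projects onto divergence-free fields of mean zero and
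$$D_A=\nabla-ie\,\kappa_c*A,\qquad n=|\varphi|^2,\qquad \Phi=G*n,\qquad \boldsymbol j=2\,\mathrm{Im}(\bar\varphi D_A\varphi).$$
We treat two choices of $\kappa_c$ together, each with its own small parameter:

- *Point charges:* $\kappa_c=\delta$. Here we assume $\int\kappa_1=1$ and set $\varepsilon=\rho^{-1/6}+\Lambda^{-2}$.
- *Regularized equations,* as in [14]: $\kappa_c=\kappa$. Here $\varepsilon=\rho^{-1/6}$.

For $V=0$, (1.2) is the Maxwell–Schrödinger system. For $V\neq0$ it is the Hamiltonian dynamics of the Ginzburg–Landau energy. The conserved energy per volume is
$$\mathcal E=\frac1M\int\Big(|D_A\varphi|^2+4\pi\mathfrak a n^2+\frac{e^2}2\Phi n+\frac12|E|^2+\frac12|\nabla A|^2\Big).$$
With $\tilde u(k)=M^{-1/2}\int e^{-ikx}u$, the classical mode function is $\alpha=(2|k|)^{-1/2}\epsilon_\lambda\cdot(|k|\tilde A-i\tilde E)$.

The basic example of an initial state is
$$\Psi_0=Z^{-1}\prod_j\varphi_0(x_j)\prod_{j<k}f(x_j-x_k)\otimes\mathcal W(\sqrt\rho\,\alpha_0)\Omega. \tag{1.3}$$
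Here $Z$ normalizes, $\mathcal W$ is the Weyl operator, $\Omega$ is the vacuum, and
$$f(x)=1-\big(1-f_0(\rho x)\big)\zeta(x/\ell),\qquad \ell=\rho^{-7/18}.$$
The cutoff $\zeta$ is smooth, radial and nonincreasing, with $\zeta=1$ for $|x|\le\frac12$ and $\zeta=0$ for $|x|\ge1$. For $V=0$, (1.3) is a product state.

## 2. Main result

As in [14], the regularity of the classical solution is a hypothesis.

**Definition 2.1.** A solution of (1.2) on $[0,t_0]\times\mathbb T$ belongs to $\mathcal G(K,t_0)$ if

(a) $\int n=M$;

(b) $\varphi$, $A$, $\Phi$ and their space-time derivatives up to order six are bounded by $K$;

(c) $\int_{z+[0,1]^3}n\ge1/K$ for all $z\in\mathbb Z^3$ and all times.

The function $\varphi$ may have zeros, so vortices are allowed.

Fix $0\le\chi\in C_c^\infty((-2,2)^3)$, positive on $[-1,1]^3$, whose integer translates sum to one. For $z\in\mathbb Z^3/L\mathbb Z^3$ let $\chi_z$ be the periodized translate, and let $U_z=\{x\in\mathbb T:|x-z|_\infty\le6\}$. Let $\gamma_t$ be the one-particle reduced density matrix of the charges, normalized by $\mathrm{Tr}\,\gamma_t=M$. We compare the quantum and classical states through $d=d_1+d_2+d_3+d_4$, where
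$$d_1(t)=\frac1M\sum_z\mathrm{Tr}\Big|1_{U_z}\big(\gamma_t-|\varphi_t\rangle\langle\varphi_t|\big)1_{U_z}\Big|,$$
$$d_2(t)=\frac1M\sum_z\Big\langle\Psi_t,\Big|\frac1\rho\sum_j\chi_z(x_j)-\int\chi_zn_t\Big|\Psi_t\Big\rangle,$$
$$d_3(t)=\frac1M\sum_{k,\lambda}|k|\,\big\|\big(\rho^{-1/2}a(k,\lambda)-\alpha_t(k,\lambda)\big)\Psi_t\big\|^2,$$
$$d_4(t)=\frac1M\int\big\|\big(\mathbb A(x)-\kappa*A_t(x)\big)\Psi_t\big\|^2dx.$$
The excess energy per particle is $d_0=(N^{-1}\mathfrak h(\Psi_0,\Psi_0)-\mathcal E)_+$.

**Theorem 2.2.** *Assume (A1) and (A2). There are constants $\rho_0$ and $C$, depending only on $V,\kappa_1,e,K,t_0$, such that the following holds for all $L$, $N$, $\Lambda$ with $\rho\ge\rho_0$ and every solution in $\mathcal G(K,t_0)$. If $d(0)+d_0\le K$, then*
$$\sup_{0\le t\le t_0}d(t)\le C\big(d(0)^{1/4}+d_0^{1/2}+\varepsilon^{1/2}\big). \tag{2.1}$$
*If $\Lambda^2\le\rho$, and either $V=0$ or $|\varphi_0|$ is $\mathbb Z^3$-periodic, then the initial state (1.3) gives*
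$$\sup_{0\le t\le t_0}d(t)\le C\big(\varepsilon+\Lambda\rho^{-1/2}\big)^{1/2}. \tag{2.2}$$

Unlike the theorem in [14], this does not assert Bose–Einstein condensation. The next result shows that condensation can fail completely while Theorem 2.2 applies.

**Theorem 2.3.** *Let $V=0$, $\kappa=0$ and $\Psi_0=M^{-N/2}\otimes\Omega$, so that $\|\gamma_0\|_{\rm op}=M$. If $L\to\infty$ and $N/M$ tends to any positive finite limit, then for every $t_0>0$*
$$\int_0^{t_0}\frac{\|\gamma_t\|_{\rm op}}{M}\,dt\longrightarrow0.$$

**Remark 2.4.** A smooth solution on the unit torus with $\int n=1$ lifts to every $\mathbb T$, with the same $K$. The state (1.3) is then invariant under lattice translations, so (2.2) holds in each cell separately. Letting first $L\to\infty$ and then $\rho\to\infty$, with $1\ll\Lambda\ll\sqrt\rho$, we obtain the equations for point charges. For $\Lambda=\rho^{1/3}$ the error is $O(\rho^{-1/12})$. The exponents are not optimized.

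**Remark 2.5.** Smooth periodic data have smooth local solutions, by the usual energy estimate for $(\varphi,A,E)$ in $H^s\times H^s\times H^{s-1}$. For the global theory on $\mathbb R^3$ with $\mathfrak a=0$ see [16]. Explicit global solutions for point charges are
$$\varphi=e^{-i(e^2b^2+8\pi\mathfrak a)t},\qquad A=b\big(\cos(kx_3-\varpi t),\sin(kx_3-\varpi t),0\big),\qquad \varpi^2=k^2+2e^2,$$
with $b\in\mathbb R$ and $k\in2\pi\mathbb Z\setminus\{0\}$. Theorem 2.2 thus derives the massive dispersion law of light in an infinitely extended charged Bose gas.

**Remark 2.6.** Without periodicity, Theorem 2.2 controls averages over cells and does not resolve a single disturbance in an infinite sample. We prove Theorem 2.3 only without the transverse field.

## 3. Comparison with the literature

Leopold and Pickl [14] derived the regularized Maxwell–Schrödinger system in a regime that corresponds to $M=1$. Their constants grow like $\exp(C\Lambda^4t)$, and they suggested the Gross–Pitaevskii regime as an extension. Falconi and Leopold [9] added control of the soft photons, and Leopold [13] treated fermions. The classical limit for a fixed number of charges is studied in [1, 12].

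For neutral bosons, the Gross–Pitaevskii equation was derived by Erdős, Schlein and Yau [8], by Pickl [20], and by Benedikter, de Oliveira and Schlein [3]. Olgiati [17] included an external magnetic field. Large volumes with a bounded pair potential were treated by Deckert, Fröhlich, Pickl and Pizzo [5] for $M^3\ll\rho$, and by Petrat, Pickl and Soffer [18] for $M\le\rho^{1-c}$. The recent preprint [22] studies weakly interacting bosons with the volume sent to infinity before the density. For the charged Bose gas, Foldy's formula for the ground state energy [11] was established by Lieb and Solovej [15].

We know of no earlier derivation of (1.2) that is uniform in the volume, and of none that combines the Gross–Pitaevskii scaling with a quantized field.

Several of our tools come from earlier work.

- The counting method is due to Pickl [19], and the functional $d_3$ is from [14].
- Correcting a counting functional by the scattering solution goes back to [20].
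- The nearest-neighbor factor $J$ and the inequality behind (8.5) are Dyson's [7]. We use $J$ as an oscillating test function, in the manner of Cioranescu and Murat [4].
- Subtracting from the energy its linearization at a classical solution is the modulated energy method; see for example [21, 2].
- Section 9 uses Dobrushin's contraction argument [6].

## 4. Notations

Constants $C,c>0$ have the dependence stated in Theorem 2.2. Time arguments are usually omitted.

We represent $\mathcal F$ as an $L^2$ space on which $\mathbb A$ acts by multiplication. We write $\Psi=\Psi(x,X)$, where $x=x_1$ and $X$ collects $x_2,\dots,x_N$ and the field variable. One-particle operators act on $x$, and $D=D_1$. Functions of $X$ always involve only the particles $k\ge2$. A hat on such a function means that it is formed with all $N$ particles. For example,
$$n_z=\rho^{-1}\sum_{k\ge2}\chi_z(x_k),\qquad \hat n_z=\rho^{-1}\sum_{j\ge1}\chi_z(x_j).$$

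The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the full Hilbert space, and $\langle F\rangle=\langle\Psi,F\Psi\rangle$. At fixed $X$, $(\cdot,\cdot)$ is the scalar product of $L^2(\mathbb T)$ and $|\cdot|_z$ is the norm of $L^2(U_z)$. We write $\iint$ for integration over $x$ and $X$, and
$$\Sigma[F_z]=\sum_z\int dX\,F_z,\qquad \mathsf M[F]=M^{-1}\langle F\rangle.$$
If $\hat F$ is symmetric in all particles, then
$$\langle u(x_1)\hat F\rangle=\mathsf M\Big[\hat F\,\rho^{-1}\sum_ju(x_j)\Big]. \tag{4.1}$$

The kinetic and short-range energy per particle is $q(\Psi)=q(\Psi,\Psi)$, where
$$q(\xi,\xi')=\iint\Big(\overline{D\xi}\cdot D\xi'+\frac12\sum_{k\ge2}V_\rho(x-x_k)\bar\xi\xi'\Big).$$
A subscript on $q$ restricts the domain of integration. The diamagnetic and Sobolev inequalities give $\|\xi\|_{L^6(U_z)}\le C(|D\xi|_z+|\xi|_z)$.

For a real vector field $b$ we put
$$\mathsf j_b=-i(2b\cdot D_A+\operatorname{div}b),\qquad \mathcal J(b)=2\,\mathrm{Im}\langle\Psi,b\cdot D\Psi\rangle.$$
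Thus $\mathsf j_b$ is symmetric and $(\varphi,\mathsf j_b\varphi)=\int b\cdot\boldsymbol j$. Finally, $\mathcal A=\mathbb A-\kappa_c*A$, so that $D=D_A-ie\mathcal A$, and $\Phi_X=\rho^{-1}\sum_{k\ge2}G(\cdot-x_k)$.

## 5. Organization of the proof

In a large volume the energy controls the electric field but not the electrostatic potential. The phase of the condensate therefore drifts between distant regions. Also, no moments of the local density and field beyond those in the energy are available. We proceed as follows.

(a) Sections 6 and 7 introduce a functional $\beta$ that compares $\Psi$ with $\varphi$ up to a separate complex factor in each cell, and relate it to $d$.

(b) Section 8 proves a Gronwall estimate. Local observables are dressed with the scattering solution and switched off in overcrowded cells. Their derivatives can then be computed up to quadratic errors, and energy conservation closes the estimate.

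(c) Section 9 treats the states (1.3). Sections 10 and 11 prove the two theorems.

## 6. The counting functional

Let $m_z=\int\chi_zn$, so that $c\le m_z\le K^2$. Define
$$p_z=\frac{|\chi_z\varphi\rangle\langle\chi_z\varphi|}{m_z},\qquad P=\sum_zp_z,\qquad Q=1-P,\qquad c_z(X)=\frac{(\chi_z\varphi,\Psi)}{m_z}.$$
Then $0\le p_z\le\chi_z$, $0\le Q\le1$ and $P\varphi=\varphi$. Also $|c_z|\le C|\Psi|_z$.

**Definition 6.1.** With $\Gamma(s)=\sqrt{1+s^2}-1$, let $\beta=\beta^a+\beta^b+\beta^c+\beta^d$, where
$$\beta^a=\langle Q\rangle=\Sigma\Big[\int\chi_z|\Psi-c_z\varphi|^2\Big],\qquad \beta^b=d_3,\qquad \beta^c=\mathsf M\Big[\sum_z\Gamma(\hat n_z-m_z)\Big],\qquad \beta^d=d_4.$$

For $L=1$, $\beta^a$ is the functional of [19].

If $z,z'$ are nearest neighbors, both $\chi_z$ and $\chi_{z'}$ are bounded below on a common unit cube. That cube has mass at least $1/K$, so
$$|c_z-c_{z'}|^2\le C\int\chi_z|\Psi-c_z\varphi|^2+C\int\chi_{z'}|\Psi-c_{z'}\varphi|^2.$$
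Chaining this inequality gives
$$\Sigma\Big[|\Psi-c_z\varphi|_z^2+\sum_{|z'-z|_\infty\le8}|c_z-c_{z'}|^2\Big]\le C\beta^a. \tag{6.1}$$

## 7. Relation to reduced density matrices

**Lemma 7.1.** $\beta\le d$ *and* $d_1+d_2\le C\sqrt{\beta^a+\beta^c}$.

*Proof.* The operator $\chi_z-p_z$ lies between $0$ and $1_{U_z}$ and annihilates $\varphi$. Hence $\beta^a\le d_1$. From $\Gamma(s)\le|s|\le C(\Gamma(s)+\sqrt{\Gamma(s)})$ we get $\beta^c\le d_2\le2$ and $d_2\le C\sqrt{\beta^c}$.

We have $M^{-1}\gamma=\int dX\,|\Psi\rangle\langle\Psi|$. On $U_z$, replace $\Psi$ by $c_z\varphi$. The sum of the trace norm errors is at most $C\Sigma[|\Psi|_z|\Psi-c_z\varphi|_z]\le C\sqrt{\beta^a}$. Moreover,
$$m_z|c_z|^2=(\Psi,\chi_z\Psi)-\int\chi_z|\Psi-c_z\varphi|^2. \tag{7.1}$$
With (4.1), this gives $\sum_z|\int dX|c_z|^2-M^{-1}|\le C(\beta^a+d_2)$. ∎

## 8. Estimates on the time derivative

Throughout this section $\beta(0)+d_0\le C$. Put
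$$\omega=\beta^a+\beta^c+\beta^d+\varepsilon,\qquad R=1/\lceil\rho^{5/18}\rceil.$$
For large $\rho$ we have $2R_0/\rho\le\ell$, $2\ell\le R\le\frac18$, and
$$\ell^{1/2}+\rho\ell^3+(\rho\ell)^{-1}+R+(\rho R^3)^{-1}+R^2/\ell\le C\varepsilon. \tag{8.1}$$

We call a family $F_z(x,X)$ *stable* if there are functions $\hat F_z(x;x_1,X)$, symmetric in $x_1,\dots,x_N$, with $|F_z-\hat F_z|_z\le C\varepsilon$ for all $x_1$ and $X$. We write $[F]^2=\mathsf M[\sum_z|F_z|_z^2]$. For example, $\mathcal A$ is stable and $[\mathcal A]^2\le C\omega$, because
$$\|(\kappa-\kappa_c)*u\|_\infty\le C\varepsilon\|u\|_{C^2}.$$

### 8.1 Preliminary estimates

**The Coulomb energy.** Let $G^\ell$ be the convolution kernel with multiplier $|k|^{-2}(1+\ell^2k^2)^{-1}$, $k\ne0$. With $\hat n=\rho^{-1}\sum_j\delta_{x_j}$, define
$$\mathcal C=\tfrac12\mathsf M\big[(\hat n-n,G^\ell*(\hat n-n))\big]\ge0.$$

**Lemma 8.1.** *We have*
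$$\frac1{N\rho}\Big\langle\sum_{j<k}G(x_j-x_k)\Big\rangle\ge\mathcal C+\langle\Phi\rangle-\frac1{2M}\int\Phi n-C\varepsilon. \tag{8.2}$$
*If $F_z$ is $\Phi_X-\Phi$ minus its mean over $U_z$, then $F$ is stable and $[F]^2\le C(\mathcal C+\varepsilon)$.*

*Proof.* The difference $G-G^\ell$ is a periodized Yukawa potential minus its mean $\ell^2/M$. Thus $G\ge G^\ell-\ell^2/M$ and $\|G-G^\ell\|_1\le2\ell^2$. Also $G^\ell(0)\le C/\ell$. Adding the diagonal terms and expanding around $n$ proves (8.2).

Stability follows from $|G(x)|\le C/|x|$. Use Poincaré's inequality for the frequencies $|k|\le1$ and the trivial bound for the others. This bounds $\sum_z|\hat F_z|_z^2$ by the quadratic form in $\hat n-n$ with multiplier $C\min(1,k^2)|k|^{-4}$, which is dominated by that of $CG^\ell$. ∎

Energy conservation now gives
$$q(\Psi)+\beta^b\le C. \tag{8.3}$$

**The correlation factor.** The functions $1-f$ and $\nabla f$ are supported in $|x|\le\ell$, and
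$$0\le1-f\le\frac{C}{\rho|x|},\qquad |\nabla f|\le C\min\Big(\rho,\frac1{\rho|x|^2}\Big),\qquad \|\nabla f\|_{6/5}\le\frac{C\ell^{1/2}}\rho.$$
For $\xi\in W^{1,1}$ vanishing on the hard core, the scattering equation gives
$$\int\Big(\nabla f\cdot\nabla\xi+\frac12V_\rho f\xi\Big)=\frac{4\pi\mathfrak a}{\rho}\int u_\ell\,\xi. \tag{8.4}$$
Here $u_\ell=(4\pi)^{-1}1_{|x|\ge\ell/2}\Delta(\zeta(x/\ell)/|x|)$, so $\int u_\ell=1$ and $|u_\ell|\le C\ell^{-3}$.

Define
$$J(x,X)=\min_{k\ge2}f(x-x_k),$$
$$w=|\nabla J|^2+\frac12\sum_{k\ge2}V_\rho(x-x_k)J^2+\frac{\mathfrak a}{\rho\ell^3}1\Big(\frac\ell2\le\min_{k\ge2}|x-x_k|\le\ell\Big).$$
Then $w\le\sum_kw_0(x-x_k)$ for a function $w_0$ supported in $|x|\le\ell$ with $\int w_0\le C/\rho$.

Let $C_k$ be the set of points of the ball $B(x_k,\ell)$ whose nearest particle is $x_k$. We claim that
$$\iint_{C_k}w|\xi|^2\le Cq_{C_k}(\xi). \tag{8.5}$$
The set $C_k$ is star-shaped about $x_k$. Fix a ray from $x_k$, and let $q_{\rm ray}=\int((\partial_s|\xi|)^2+\frac12V_\rho|\xi|^2)s^2ds$ be the energy of $|\xi|$ on its part in $C_k$. Test the equation for $f_\rho=f_0(\rho\,\cdot)$ with $|\xi|$ on $[0,s]$ and use Cauchy–Schwarz. This gives Dyson's bound
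$$s^2f_\rho'(s)|\xi(s)|^2\le q_{\rm ray}.$$
The first term of $w$ is handled by $0\le f'\le Cf_\rho'$ and $\int f'\le1$. The third is handled by $s^2f'_\rho=\mathfrak a/\rho$ for $s\ge\ell/2$, and the second by $J\le1$. Angular integration and the diamagnetic inequality prove (8.5).

**Overcrowded cells.** Let $\chi_z^+=\sum_{|z'-z|_\infty\le9}\chi_{z'}$, which equals one for $|x-z|_\infty\le7$. Put
$$y_z=\rho^{-1}\sum_{k\ge2}\chi_z^+(x_k),\qquad K_1=2K^2+2,\qquad K_2=19^3K_1.$$
Choose a smooth nonincreasing $\theta$, equal to one on $[0,K_2+1]$ and to zero on $[K_2+2,\infty)$. Set
$$\theta_z=\theta(y_z),\qquad \iota_z=1(y_z>K_2),\qquad 1_z=1(y_z<K_2+2),\qquad s_z=1_z|\Psi|_z.$$
If $1_z=1$, at most $C\rho$ particles are near $U_z$. In that case
$$|1-J|_z+\|\nabla J\|_{L^{6/5}(U_z)}\le C\varepsilon,\qquad \int_{U_z}w\le C. \tag{8.6}$$

**Lemma 8.2.** *If $0\le F_z(X)\le\hat F_z$ with $\hat F_z$ symmetric, then*
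$$\Sigma[F_zs_z^2]\le C\,\mathsf M\Big[\sum_z\hat F_z\Big]. \tag{8.7}$$
*Moreover,*
$$\Sigma\Big[\iota_z\sum_{|z'-z|_\infty\le20}|\Psi|_{z'}^2\Big]\le C\beta^c. \tag{8.8}$$

*Proof.* The first bound follows from (4.1), since $1_z\le1(\hat y_z<K_2+3)$.

If $\hat y_z>K_2$, the largest summand $\hat n_{z'}$ of $\hat y_z$ exceeds $K_1\ge2m_{z'}+2$. Hence
$$\hat y_z1(\hat y_z>K_2)\le C\sum_{|z'-z|_\infty\le9}\Gamma(\hat n_{z'}-m_{z'}). \tag{8.9}$$
Now use (4.1) and $\hat y_{z'}1(\hat y_z>K_2)\le\hat y_z1(\hat y_z>K_2)+\hat y_{z'}1(\hat y_{z'}>K_2)$. ∎

A *local family* consists of operators $T_z$ on $L^2(\mathbb T)$, independent of $X$, whose kernels are bounded by $C$ and supported in $\{|x-z|_\infty\le5\}^2$. It is *smooth* if the first two $x$-derivatives and the time derivative of the kernels are also bounded by $C$. We write
$$T=\sum_zT_z,\qquad g=\sum_zg_z,\qquad g_z=\theta_zT_z\Psi\quad\text{or}\quad g_z=\theta_zT_zJ\Psi.$$
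Pointwise, $|g_z|\le Cs_z$. For a smooth family, $D_Ag$ and $D_A^2g$ again come from local families.

The main example is $v=\sum_z\theta_zp_z\Psi$. We decompose
$$\Psi=Jv+r,\qquad \mathcal K=q(r),$$
and write $\simeq$ for equality up to $O(\omega+\sqrt{\omega\mathcal K})$.

On $U_z$ we have $v-c_z\varphi=\sum_{z'}(\theta_{z'}c_{z'}-c_z)\chi_{z'}\varphi$. Thus (6.1) and (8.6)–(8.8) give
$$\|\Psi-v\|+\|r\|+\|\mathcal Ag\|\le C\sqrt\omega,\qquad \|(1-J)g\|\le C\varepsilon,\qquad q(Jv)\le C(1+\omega). \tag{8.10}$$
For $\xi\in\{\Psi,Jv\}$, Hölder's inequality, (8.3) and (8.6) give
$$\iint\big(|\nabla J||\xi|+(1-J)|D\xi|\big)|g|\le C\varepsilon(1+\omega)\le C\omega. \tag{8.11}$$
By (8.6) and (8.8), the factors $J$ and $\theta_z$ can be removed from bounded expressions:
$$\begin{aligned}\langle\xi,g\rangle&=\langle\Psi,T\Psi\rangle+O(\beta^c+\varepsilon)&&\text{for }\xi\in\{\Psi,J\Psi\},\\ \langle\xi,g\rangle&=\langle P\Psi,T\Psi\rangle+O(\beta^c+\varepsilon)&&\text{for }\xi\in\{v,Jv\}.\end{aligned} \tag{8.12}$$

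**Replacing $\Psi$ by $\varphi$.** We say that $\xi$ has *profile* $\xi^\circ$ if $\xi^\circ(x)$ is bounded by $C$ and $\Sigma[\theta_z|\xi-c_z\xi^\circ|_z^2]\le C\omega$. By (6.1), (8.6) and (8.8), the functions $\Psi,J\Psi,v,Jv$ have profile $\varphi$, and $D_Av$ has profile $D_A\varphi$. The next lemma takes the place of global condensation.

**Lemma 8.3.** *If $\xi$ has profile $\xi^\circ$ and $F$ is stable, then*
$$\Big|\Sigma[(\xi,F_zg_z)]-\mathsf M\Big[\sum_z(\xi^\circ,F_zT_z\varphi)\Big]\Big|\le C\big(\omega+\sqrt\omega\,[F]\big).$$

*Proof.* Put $t_z=(\xi^\circ,F_zT_z\varphi)$, so that $|t_z|\le C|F_z|_z$. Replace $\xi$ by $c_z\xi^\circ$ and $g_z$ by $\theta_zc_zT_z\varphi$, and then use (7.1). This gives
$$\Big|(\xi,F_zg_z)-\theta_zt_z\frac{(\Psi,\chi_z\Psi)}{m_z}\Big|\le C\theta_z|F_z|_zs_z\big(|\xi-c_z\xi^\circ|_z+|\Psi-c_z\varphi|_z+\varepsilon s_z\big).$$
By (8.7), $\Sigma[|F_z|_z^2s_z^2]\le C([F]^2+\varepsilon^2)$. Cauchy–Schwarz shows that the total error has the claimed size.

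Next, $|\theta_zt_z-\hat\theta_z\hat t_z|\le C1_z(\varepsilon+|t_z|/\rho)$. After this replacement, (4.1) turns the main term into $\mathsf M[\sum_z\hat t_z\hat\theta_z\hat n_z/m_z]$. The factor $\hat\theta_z\hat n_z/m_z$ is bounded, so (8.9) gives
$$|\hat\theta_z\hat n_z/m_z-1|^2\le C\sum_{|z'-z|_\infty\le9}\Gamma(\hat n_{z'}-m_{z'}).$$
Cauchy–Schwarz and $|\hat t_z-t_z|\le C\varepsilon$ finish the proof. ∎

**The density on small scales.** Divide each unit cube into boxes of side $R$. On each box, let $\nu$ be the number of particles $k\ge2$ in it, divided by $\rho R^3$.

Call particle $k$ *good* if $\nu(x_k)\le K_1$ and no other particle of $X$ lies within distance $2\ell$. Otherwise call it *bad*. Define $\bar\nu$ like $\nu$, but counting only good particles. Let $\mathcal B$ be the union of the balls $B(x_k,\ell)$ of the bad particles. The balls of good particles are disjoint from each other and from $\mathcal B$, so $\mathcal B=\bigcup_{k\text{ bad}}C_k$.

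Adding a particle changes $\bar\nu$ by at most $K_1$ on at most $27$ boxes. Hence $\bar\nu$ is stable.

**Lemma 8.4.** *We have*
$$\mathsf M\Big[\int(\nu-\bar\nu)+\int(\bar\nu-n)^2\Big]\le C\omega,\qquad \mathsf M\Big[\int\bar\nu u\Big]=\langle u\rangle+O(\omega\|u\|_{C^1}). \tag{8.13}$$
*For every smooth local family,*
$$\iint_{\mathcal B}\big(w|g|^2+|Dg|^2\big)\le C\omega,\qquad q_{\mathcal B}(Jv)+q_{\mathcal B}(\Psi)\le C(\omega+\mathcal K). \tag{8.14}$$

*Proof.* Let $n_R$ be the box average of $n$. Put $F=\max(-1,\min(1,\nu-n_R))$ and $I=\mathsf M[\int F(\nu-n_R)]$. Then $F$ is stable and $[F]^2\le CI$.

Permutation symmetry gives $\langle F(x_1,X)\rangle=\mathsf M[\int F\nu]+O((\rho R^3)^{-1})$. On the other hand, (8.10) and Lemma 8.3 give
$$\langle F\rangle=\mathrm{Re}\langle2\Psi-v,Fv\rangle+O(\omega)=\mathsf M\Big[\int Fn_R\Big]+O(\omega+\sqrt{\omega I}).$$
Hence $I\le C\omega$. In particular, the expected fraction of particles in boxes with $\nu>K_1$ is at most $2I$.

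The probability that $x_1$ has a neighbor within distance $2\ell$ is at most
$$\Sigma\big[\iota_z|\Psi|_z^2+2|\Psi-c_z\varphi|_z^2+C\rho\ell^3s_z^2\big]\le C\omega.$$
This proves $\mathsf M[\int(\nu-\bar\nu)]\le C\omega$. The rest of (8.13) follows from $R\le C\varepsilon$ and
$$(\bar\nu-n_R)^2\le C\big(F(\nu-n_R)+\nu-\bar\nu\big).$$

For (8.14), note that $\int_{\mathcal B}w|g_z|^2dx\le Cs_z^2\int_{U_z}(\nu-\bar\nu)$. The last integral changes by at most $C\varepsilon$ when a particle is added, so (8.7) applies. The term $|Dg|^2$ is controlled by (8.10) and $1_z|\mathcal B\cap U_z|\le C\rho\ell^3$. Taking $g=v$ bounds $q_{\mathcal B}(Jv)$. Finally, $q_{\mathcal B}(\Psi)\le2\mathcal K+2q_{\mathcal B}(Jv)$. ∎

**The effective interaction.** Half of the coefficient $8\pi\mathfrak a$ comes from the kinetic energy of the first particle, and half from that of its collision partner.

**Lemma 8.5.** *For a smooth local family and $\xi\in\{\Psi,Jv\}$, put*
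$$\mathcal N(\xi)=\langle\xi,ng\rangle+\mathsf M[(\varphi,(\bar\nu-n)T\varphi)].$$
*Then*
$$q(\xi,Jg)\simeq-\langle\xi,D_A^2g\rangle-e\,\mathsf M[(\varphi,\mathsf j_{\mathcal A}T\varphi)]+4\pi\mathfrak a\,\mathcal N(\xi), \tag{8.15}$$
$$\sum_{k\ge2}\Big(\langle D_k\Psi,(\nabla_kJ)g\rangle+\frac12\langle\Psi,V_\rho(x-x_k)Jg\rangle\Big)\simeq4\pi\mathfrak a\,\mathcal N(\Psi). \tag{8.16}$$

*Proof. Step 1.* Let $\mu=\rho^{-1}\sum_{k\text{ good}}u_\ell(x-x_k)$. We first show that
$$\langle\xi,\mu g\rangle\simeq\mathcal N(\xi). \tag{8.17}$$
Put $u=\bar\xi g_z$. Let $x_k$ lie in the box $b$, and let $b^*$ be the concentric cube of side $3R$. The Sobolev–Poincaré inequality and $\|u_\ell\|_{3/2}\le C/\ell$ give
$$\Big|\int u_\ell(x-x_k)u-R^{-3}\int_bu\Big|\le C\ell^{-1}\|\nabla u\|_{L^{3/2}(b^*)}.$$
Each box contains at most $K_1\rho R^3$ good particles. Summing over the $O(R^{-3})$ relevant boxes with Hölder's inequality,
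$$\Big|\int(\mu-\bar\nu)u\Big|\le\frac{CR^2}{\ell}\|\nabla u\|_{3/2}\le C\varepsilon\big(|D\xi|_zs_z+\|\xi\|_{L^6(U_z)}|Dg_z|_z\big).$$
The total error is $O(\omega)$. Lemma 8.3 with $F=\bar\nu-n$, together with (8.13), proves (8.17).

*Step 2.* We have the identity
$$q(\xi,Jg)=\langle JD\xi-\xi\nabla J,Dg\rangle+\iint\Big(\nabla J\cdot\nabla(\bar\xi g)+\frac12\sum_kV_\rho(x-x_k)J\bar\xi g\Big).$$
In the last integral the good balls contribute $4\pi\mathfrak a\langle\xi,\mu g\rangle$, by (8.4). The set $\mathcal B$ contributes $O(\sqrt\omega\sqrt{\omega+\mathcal K})$, by Cauchy–Schwarz, (8.5) and (8.14).

In the first term write $Dg=D_Ag-ie\mathcal Ag$. By (8.11),
$$\langle JD\xi-\xi\nabla J,D_Ag\rangle\simeq\langle D\xi,D_Ag\rangle=-\langle\xi,D_A^2g\rangle+\langle\xi,ie\mathcal A\cdot D_Ag\rangle.$$
The vector $JD\xi-\xi\nabla J$ equals $J^2Dv$ for $\xi=Jv$, and $J^2Dv+JDr-r\nabla J$ for $\xi=\Psi$. By (8.5) and (8.10), it differs from $D_Av$ by $O(\sqrt{\omega+\mathcal K})$ in norm. Its pairing with $-ie\mathcal Ag$ is therefore $\simeq\langle D_Av,-ie\mathcal Ag\rangle$.

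By Lemma 8.3 and $\operatorname{div}\mathcal A=0$, each of the two terms containing $\mathcal A$ is $\simeq\mathsf M[(\varphi,ie\mathcal A\cdot D_AT\varphi)]$. This proves (8.15).

*Step 3.* Let $\ell_k=\min_{l\ne1,k}|x-x_l|$. The condition $\ell_k\ge\ell$ does not involve $x_k$, and it implies $J=f(x-x_k)$. On this set, apply (8.4) to $\bar\Psi g$ in the variable $x_k$. The corresponding part of the left side of (8.16) becomes
$$4\pi\mathfrak a\langle\Psi,\mu'g\rangle-\sum_k\iint1(\ell_k\ge\ell)\,\bar\Psi\,\nabla_kJ\cdot D_kg,\qquad \mu'=\frac1\rho\sum_k1(\ell_k\ge\ell)u_\ell(x-x_k).$$
Outside $\mathcal B$ we have $\mu'=\mu$. On $\mathcal B$ we have $\mu=0$ and $\mathfrak a|\mu'|\le Cw$. By (8.5), (8.14) and (8.17), the first term is $\simeq4\pi\mathfrak a\mathcal N(\Psi)$.

For the second term, differentiating $g_z$ gives $|D_kg_z|\le C1_z(\rho^{-1}\|\Psi\|_{L^6(U_z)}+|D_k\Psi|_z)$. That term is therefore bounded by
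$$\frac{C\ell^{1/2}}\rho\,\Sigma\Big[1_z\sum_{k:\,x_k\in U_z}\big(\|\Psi\|_{L^6(U_z)}^2+|D_k\Psi|_z^2\big)\Big]\le C\varepsilon. \tag{8.18}$$
Here we exchanged $x_1$ and $x_k$, used that $U_z$ contains at most $C\rho$ particles, and applied (8.3).

It remains to treat $\ell_k<\ell$. There the integrand vanishes unless $x\in\mathcal B$, and $\nabla_kJ=-1_{C_k}\nabla J$. By Cauchy–Schwarz and (8.14), it suffices to prove
$$\sum_k\iint1(|x_1-x_k|<\ell_k<\ell)\,|D_k\Psi|^2\le Cq_{\mathcal B}(\Psi).$$
Exchange $x_1$ and $x_k$. The condition then says that $x_1$ is the nearest neighbor of $x_k$ and that $x_k$ has a second neighbor within distance $\ell$. So $k$ is bad and $x_1\in\mathcal B$. A point is the strict nearest neighbor of only boundedly many others, since their directions are more than $60^\circ$ apart. This proves (8.16). ∎

**Lemma 8.6.** *If $b(x,X)$ is real and $|b|+|\operatorname{div}_xb|\le C$, then*
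$$\mathcal J(b)\simeq\mathrm{Re}\langle2\Psi-v,\mathsf j_bv\rangle-2e\langle v,b\cdot\mathcal Av\rangle.$$

*Proof.* The operator $B=\mathsf j_b-2e\,b\cdot\mathcal A$ is symmetric, and
$$\mathcal J(b)=\langle B\rangle=\langle r,Br\rangle+\mathrm{Re}\langle2\Psi-Jv,BJv\rangle.$$
The first term is $O(\|r\|\|Dr\|)=O(\sqrt{\omega\mathcal K})$. In the second, write $BJv=JBv-2i(b\cdot\nabla J)v$ and discard the last summand by (8.11). In the part containing $\mathsf j_b$, remove $J$ by (8.10). In the part containing $\mathcal A$, use $\|J(2\Psi-Jv)-v\|\,\|\mathcal Av\|\le C\omega$. ∎

### 8.2 Bound on the kinetic energy and on $\beta^b$

For a self-adjoint local family put $\mathcal O_T=\sum_z\theta_zJT_zJ$. We use this for $T=P$ and for
$$S=hP+Ph-PhP=\sum_zS_z,\qquad S_z=hp_z+p_zh-\tfrac12(p_zhP+Php_z).$$
Both families are smooth, and $S\varphi=h\varphi$.

Let $\bar A=\rho^{-1/2}\langle\hat A\rangle-A$ and $\bar E=\rho^{-1/2}\langle\hat E\rangle-E$. Then $M^{-1}\int(|\bar E|^2+|\nabla\bar A|^2)\le2\beta^b$. The multiplier of $\kappa-\kappa_c$ is bounded by $C\varepsilon k^2$, so (8.3) gives
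$$\mathsf M\Big[\int\mathcal A\cdot b\Big]=\frac1M\int\bar A\cdot(\kappa_c*b)+O(\varepsilon\|b\|_{C^1}). \tag{8.19}$$
The linearization of the energy at the classical solution is represented by
$$\mathcal L=\langle\mathcal O_S\rangle-\frac1M(\varphi,h\varphi)+\frac1M\int(E\cdot\bar E+\partial_tE\cdot\bar A).$$

**Lemma 8.7.** $\mathcal K+\mathcal C+\beta^b\le C(d_0+|\mathcal L|+\omega)$ *and* $|\mathcal L|\le C(\sqrt\beta+\varepsilon)$.

*Proof.* Start from $q(\Psi)=\mathcal K+\mathrm{Re}\,q(2\Psi-Jv,Jv)$. Apply (8.15) with $g=v$, and then (8.12) and (8.13). With $h_0=-D_A^2+4\pi\mathfrak an$ we get
$$q(\Psi)\simeq\mathcal K+\mathrm{Re}\langle2\Psi-P\Psi,h_0P\Psi\rangle+4\pi\mathfrak a\Big(\langle n\rangle-\frac1M\int n^2\Big)-e\,\mathsf M\Big[\int\mathcal A\cdot\boldsymbol j\Big].$$
For a bounded real function $u$,
$$\langle u\rangle=\mathrm{Re}\langle2\Psi-P\Psi,uP\Psi\rangle+O(\|u\|_\infty\beta^a). \tag{8.20}$$
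Add $e^2$ times (8.2), and apply (8.20) to $u=h-h_0$. Then add the identity
$$\frac{\langle H_f\rangle}N=\beta^b+\frac1M\int\Big(E\cdot\bar E-\Delta A\cdot\bar A+\frac12|E|^2+\frac12|\nabla A|^2\Big).$$
By (1.2), (8.12) and (8.19), the result is
$$N^{-1}\mathfrak h(\Psi,\Psi)-\mathcal E\ge\mathcal K+e^2\mathcal C+\beta^b+\mathcal L-C(\omega+\sqrt{\omega\mathcal K}).$$
The left side is conserved and at most $d_0$. This proves the first claim.

For the second claim use $|\langle S\rangle-M^{-1}(\varphi,S\varphi)|\le Cd_1$, Lemma 7.1 and (8.12). The field terms are bounded by (1.2), (8.19) and Cauchy–Schwarz. ∎

### 8.3 Bound on $d_t\langle\mathcal O_T\rangle$

We have $\Psi\in C(\mathbb R;\mathcal Q)\cap C^1(\mathbb R;\mathcal Q^*)$. For a bounded self-adjoint $\mathcal O$ that is differentiable in time and bounded on $\mathcal Q$, it follows that
$$d_t\langle\mathcal O\rangle=\langle\partial_t\mathcal O\rangle-2\,\mathrm{Im}\,\mathfrak h(\Psi,\mathcal O\Psi).$$
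This applies to $\mathcal O_T$, because $J$ is Lipschitz and vanishes on the hard cores. The field observables used below are covered by first replacing them with bounded functions of themselves, since their commutators with $H$ are bounded forms on $\mathcal Q$.

Put $\Xi=\omega+\mathcal K+\mathcal C+\beta^b$ and
$$T'=\partial_tT+i[h,T],\qquad \delta W=8\pi\mathfrak a(\bar\nu-n)+e^2(\Phi_X-\Phi).$$

**Lemma 8.8.** *For every smooth self-adjoint local family,*
$$d_t\langle\mathcal O_T\rangle=\langle T'\rangle-2\,\mathrm{Im}\,\mathsf M\big[(\varphi,(\delta W-e\,\mathsf j_{\mathcal A})T\varphi)\big]+O(\Xi).$$

*Proof.* Here $\mathcal O_T\Psi=Jg$ with $g_z=\theta_zT_zJ\Psi$. The field energy and the interactions among the particles $k\ge2$ commute with $\mathcal O_T$. Therefore $\mathrm{Im}\,\mathfrak h(\Psi,\mathcal O_T\Psi)$ is the imaginary part of the sum of $q(\Psi,Jg)$, the left side of (8.16), and
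$$I_1=e^2\langle J\Psi,\Phi_Xg\rangle,\qquad I_2=\sum_{k,z}\langle D_k\Psi,\theta_zJT_z(\nabla_kJ)\Psi\rangle,\qquad I_3=\sum_{k,z}\langle D_k\Psi,(\nabla_k\theta_z)JT_zJ\Psi\rangle.$$

In $\mathrm{Im}\,I_1$ we may subtract a real constant from $\Phi_X$ separately for each $z$ and $X$, because $T_z$ is self-adjoint. This is where the long-wavelength part of the potential drops out. Lemmas 8.1 and 8.3 give
$$\mathrm{Im}\,I_1=e^2\,\mathrm{Im}\Big(\langle J\Psi,\Phi g\rangle+\mathsf M[(\varphi,(\Phi_X-\Phi)T\varphi)]\Big)+O(\Xi).$$

The term $I_2$ is bounded by (8.18).

Since $|\nabla\chi_z^+|^2\le C\chi_z^+$, we have $\sum_k|\nabla_k\theta_z|^2\le C\rho^{-1}1(K_2+1<y_z<K_2+2)$. Apply Cauchy–Schwarz and exchange $x_1$ with $x_k$ as in (8.18):
$$|I_3|\le C\,\Sigma[\iota_z|\Psi|_z^2]^{1/2}\;\Sigma\Big[\iota_z\int_{\operatorname{supp}\chi_z^+}|D\Psi|^2\Big]^{1/2}.$$
Insert $\Psi=Jv+r$ in the second factor. By (8.6), (8.8) and (8.10), $|I_3|\le C\sqrt\omega\sqrt{\omega+\mathcal K}$.

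The lemma now follows from Lemma 8.5, (8.12) and $-2\,\mathrm{Im}\langle\Psi,hT\Psi\rangle=\langle i[h,T]\rangle$. ∎

### 8.4 Bounds on $\beta^a$, $\beta^c$ and $\beta^d$

**Lemma 8.9.** $\omega(t)\le C(\beta(0)+\varepsilon)+C\int_0^t\Xi(s)\,ds$.

*Proof. The term $\beta^d$.* Let $\mathcal A_0=\mathbb A-\kappa*A$ and $\mathcal E_0=\kappa*(\rho^{-1/2}\hat E-E)$. Then
$$d_t\beta^d=-\frac2M\,\mathrm{Re}\int\langle\mathcal A_0(y)\Psi,\mathcal E_0(y)\Psi\rangle\,dy.$$
Adding $i|\nabla|\mathcal A_0$ to $\mathcal E_0$ does not change this real part. The sum contains only the shifted annihilation operators $\rho^{-1/2}a-\alpha$. Hence $|d_t\beta^d|\le C\sqrt{\beta^d\beta^b}$.

*The term $\beta^c$.* Let $b=\sum_z\Gamma'(n_z-m_z)\nabla\chi_z$. The quantum and classical continuity equations, with $|\hat n_z-n_z|\le1/\rho$, give
$$d_t\beta^c=\mathcal J(b)-\mathsf M\Big[\int b\cdot\boldsymbol j\Big]+O(\varepsilon).$$
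Both $b$ and $\operatorname{div}b$ are stable. Since $\Gamma'^2\le2\Gamma$, we have $[b]^2+[\operatorname{div}b]^2+\|bv\|^2\le C\omega$. Lemmas 8.6 and 8.3 give $|d_t\beta^c|\le C\Xi$.

*The term $\beta^a$.* By (8.12), $\beta^a=1-\langle\mathcal O_P\rangle+O(\beta^c+\varepsilon)$. For $T=P$ the second term in Lemma 8.8 vanishes, because $P\varphi=\varphi$. It therefore suffices to show that $|\langle P'\rangle|\le C\beta^a$.

Put $\eta_z=\mathsf j_{\nabla\chi_z}\varphi$ and $u=\sum_z\chi_zc_z$. Then $\sum_z\eta_z=0$ and $\Psi=u\varphi+Q\Psi$. Direct computation gives
$$(\Psi,P'\Psi)=\sum_z\Big(2\,\mathrm{Re}\,\bar c_z(\eta_z,\Psi)-|c_z|^2\int\nabla\chi_z\cdot\boldsymbol j\Big),\qquad (\eta_z,u\varphi)=\int\nabla\chi_z\cdot(u\boldsymbol j-in\nabla u).$$
The terms containing $\nabla u$ sum to $-i\int n|\nabla u|^2$, which has no real part. Thus
$$(\Psi,P'\Psi)=2\,\mathrm{Re}\sum_z\big((c_z-u)\eta_z,Q\Psi\big)-\sum_z\int|u-c_z|^2\,\nabla\chi_z\cdot\boldsymbol j,$$
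and (6.1) gives the required bound. ∎

### 8.5 Bound on $d_t\mathcal L$ and on $\beta$

**Lemma 8.10.** $|d_t\mathcal L|\le C\Xi$.

*Proof.* Dots denote time derivatives. Let $W=8\pi\mathfrak an+e^2\Phi$ and $E_c=\kappa_c*E$. Then $\dot h=\dot W+e\,\mathsf j_{E_c}$ and
$$S'=\dot hP+P\dot h-P\dot hP+QhP'+P'hQ.$$
The operator $hP'$ has a bounded kernel of range at most $4$ and annihilates $\varphi$. By (6.1), $\|hP'\Psi\|^2\le C\beta^a$. The last two terms therefore have expectation $O(\beta^a)$. Using (8.20), (8.12) and Lemmas 8.6 and 8.3, we get
$$\langle S'\rangle=\langle\dot W\rangle+e\mathcal J(E_c)+2e^2\,\mathsf M\Big[\int nE_c\cdot\mathcal A\Big]+O(\Xi).$$
Since $S\varphi=i\dot\varphi$, the second term in Lemma 8.8 equals
$$-\mathsf M\Big[\int\delta W\,\dot n\Big]+e\,\mathsf M\Big[\int\mathcal A\cdot(\partial_t\boldsymbol j-2enE_c)\Big].$$
Also $d_t(\varphi,h\varphi)=\int(\dot Wn+eE_c\cdot\boldsymbol j)$.

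The Heisenberg equations for the fields give $\partial_t\bar A=-\bar E$ and, for $b=\mathbb Pb$,
$$\frac1M\int b\cdot\partial_t\bar E=\frac1M\int\big(-\Delta b\cdot\bar A+e(\kappa_c*b)\cdot\boldsymbol j\big)-e\mathcal J(\kappa*b).$$
By (1.2), (8.3) and (8.19), the field part of $\mathcal L$ has derivative
$$-e\,\mathsf M\Big[\int\mathcal A\cdot\partial_t\boldsymbol j\Big]+\frac eM\int E_c\cdot\boldsymbol j-e\mathcal J(E_c)+O(\varepsilon).$$
In the sum, all terms containing $E_c$ or $\mathcal A$ cancel. We are left with
$$d_t\mathcal L=\langle\dot W\rangle-\frac1M\int\dot Wn-\mathsf M\Big[\int\delta W\,\dot n\Big]+O(\Xi).$$
The Coulomb contributions cancel up to $O(1/N)$, because $G$ is even. The others cancel up to $O(\omega)$, by (8.13). ∎

Lemmas 8.7, 8.9 and 8.10 give $\Xi(t)\le C(\sqrt{\beta(0)}+d_0+\varepsilon)+C\int_0^t\Xi$. By Gronwall's inequality,
$$\sup_{0\le t\le t_0}\beta(t)\le C\big(\sqrt{\beta(0)}+d_0+\varepsilon\big). \tag{8.21}$$

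## 9. Initial conditions

**Lemma 9.1.** *Under the assumptions of (2.2), the state (1.3) satisfies*
$$\beta(0)\le C(\ell^2+\Lambda^2/\rho),\qquad d_0\le C(\varepsilon+\Lambda^2/\rho).$$

*Proof.* For the coherent state, $\beta^b=0$ and $\beta^d\le C\Lambda^2/\rho$. The field energy has its classical value.

*Marginals.* Write $\Psi=\varphi(x)\Pi(x,X)\psi(X)$ with $\Pi=\prod_{k\ge2}f_k$ and $f_k=f(x-x_k)$. For every $X$,
$$\int(1-\Pi^2)\,dx\le N\int(1-f^2)\le CM\ell^2.$$
Thus $M\|\psi\|^2\le1+C\ell^2$ and $\beta^a\le\|\varphi(1-\Pi)\psi\|^2\le C\ell^2$.

The conditional density of one particle given the others is at most $(1+C\ell^2)n/M$. This holds both for $|\Psi|^2$ and for $|\psi|^2/\|\psi\|^2$. Their one- and two-particle marginals are therefore at most $1+C\ell^2$ times the corresponding product densities.

Let $n_1$ be $M$ times the one-particle marginal of $|\Psi|^2$. Since $\int n_1=\int n$, we have $\|n_1-n\|_1\le CM\ell^2$. Expanding $(\hat n_z-m_z)^2$ gives $\beta^c\le C(\ell^2+\rho^{-1})\le C\ell^2$.

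*Kinetic and short-range energy.* Pointwise,
$$|D_A(\varphi\Pi)|^2+\frac12\sum_kV_\rho(x-x_k)n\Pi^2\le|D_A\varphi|^2+n\sum_k\Big(|\nabla f_k|^2+\frac12V_\rho(x-x_k)f_k^2\Big)+C\sum_k|\nabla f_k|+C\sum_{k\ne l}|\nabla f_k||\nabla f_l|.$$
We have $\int|\nabla f|\le C\ell/\rho$. By (8.4), $\int(|\nabla f|^2+\frac12V_\rho f^2)\le(4\pi\mathfrak a+C\varepsilon)/\rho$. The bounds on the marginals now give
$$q(\Psi)\le\frac1M\int\big(|D_A\varphi|^2+4\pi\mathfrak an^2\big)+C(\varepsilon+\Lambda^2/\rho).$$

*Coulomb energy.* Split $G=G^1+(G-G^1)$, where $G^1$ is $G^\ell$ with $\ell=1$. The second part is a nonnegative function of integral one, minus $1/M$. By the bound on the two-particle marginal, its energy per particle exceeds the classical value by at most $C\ell^2$.

For the long-range part we need a variance bound. Let $\mathbb E_j$ be the conditional expectation over $x_j$, and let $\mathcal P=N^{-1}\sum_j\mathbb E_j$. Write $\mathrm{osc}_j$ for the oscillation in $x_j$ and $\mathrm{osc}=\sum_j\mathrm{osc}_j$. Moving one particle changes the conditional law of another by at most $C\ell^2/N$ in total variation. For large $\rho$ this gives $\mathrm{osc}(\mathcal PF)\le(1-\frac1{2N})\mathrm{osc}(F)$. Hence, for real $F$,
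$$\mathrm{Var}\,F=\sum_{m\ge0}\frac1N\sum_j\big\langle(F-\mathbb E_jF)(\mathcal P^mF-\mathbb E_j\mathcal P^mF)\big\rangle\le2\,\mathrm{osc}(F)\max_j\mathrm{osc}_j(F).$$
Each Fourier coefficient of $\hat n$ therefore has variance at most $C/\rho$. Since $0\le G^1(0)\le C$,
$$\mathsf M\Big[\rho^{-2}\sum_{j\ne k}G^1(x_j-x_k)\Big]\le\frac1M(n_1,G^1*n_1)+\frac C\rho.$$
If $V=0$, then $n_1=n$. If $n$ is periodic, so is $n_1$, and $\|G^1*(n_1+n)\|_\infty\le C$. In both cases replacing $n_1$ by $n$ costs at most $C\ell^2$. ∎

## 10. Proof of Theorem 2.2

By Lemma 7.1, $\beta(0)\le d(0)$. The estimate (8.21) shows in particular that $\beta(t)\le C$. So Lemma 7.1 gives $d(t)\le C\sqrt{\beta(t)}$, and (2.1) follows. Inserting Lemma 9.1 into (8.21) gives $\beta(t)\le C(\varepsilon+\Lambda\rho^{-1/2})$, which proves (2.2). ∎

## 11. Proof of Theorem 2.3

We show that the potential difference between distant points has fluctuations of size $\sqrt L$, and that these randomize the relative phase.

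The photons decouple and are omitted. Thus $H=-\Delta+W$ on $\mathbb T^N$, with $W=\lambda\sum_{j<k}G(x_j-x_k)$ and $\lambda=e^2/\rho$. Constants may now depend on the limiting density. The state $\Psi_t$ lies in $H^2$, is translation invariant, and has $\langle H\rangle=0$. By Hardy's inequality, $\nabla W$ defines a bounded form on $H^1$, which justifies the commutator identities below.

**Step 1: local energy.** Let $\eta$ be a smooth radial probability density, supported in the unit ball, with $\eta^\sharp(k)=\int e^{-ikx}\eta>0$ for all $k$. Put
$$G_1=G*\eta*\eta,\qquad \mu=\sum_j\delta_{x_j},\qquad \psi=G*\eta*\mu.$$
By Newton's theorem, $G-G_1=G_2-M^{-1}\int G_2$. Here $G_2\ge0$ is supported in $|x|\le2$ and has the Coulomb singularity at zero. Also
$$\sum_{j\ne k}G_1(x_j-x_k)=\|\nabla\psi\|_2^2-NG_1(0).$$
Let $B_x$ be the ball of radius $3$ around $x$, and let $N_x$ be the number of particles in it. Define the form
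$$\mathsf h_x=1+\sum_j\nabla_j^*1_{B_x}(x_j)\nabla_j+\int_{B_x}|\nabla\psi|^2+N_x^2+\sum_{j\ne k}\frac{1_{B_x}(x_j)1_{B_x}(x_k)}{|x_j-x_k|}.$$
A partition into small cubes bounds the number of pairs within distance $6$ by $C(N+\sum_{j\ne k}G_2(x_j-x_k))$. Hence $\int\mathsf h_x\,dx\le C(H+CM)$. Translation invariance gives
$$\langle\mathsf h_x\rangle_t\le C\qquad\text{for all }x\in\mathbb T,\ t\in\mathbb R. \tag{11.1}$$

**Step 2: plasma oscillations.** Fix distinct points $\hat y,\hat y'$ of the unit torus, and put $y=L\hat y$, $y'=L\hat y'$. Define
$$g=\lambda\big(G_1(\cdot-y')-G_1(\cdot-y)\big),\qquad Y=\sum_jg(x_j),\qquad \mathfrak g(x)=\big(1+\min(|x-y|,|x-y'|)\big)^{-1}.$$
Then $\int g=0$ and $|\nabla^mg|\le C\mathfrak g^{m+1}$ for $m\le4$. By scaling, $\|g\|_2^2/L$ has a positive finite limit. The form $\mathsf H=\int\mathfrak g^3\mathsf h_x\,dx$ satisfies $\langle\mathsf H\rangle_t\le C\log L$. We denote its multiplicative part by $\mathsf H_0$, and claim that
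$$|\nabla Y\cdot\nabla W-e^2Y|\le C\mathsf H_0. \tag{11.2}$$

We have $\nabla Y\cdot\nabla W=\lambda\sum_{j\ne k}\nabla g(x_j)\cdot\nabla G(x_j-x_k)$. The contribution of $G_2$ is $O(\mathsf H_0)$ after symmetrizing in $j,k$. The contribution of $G_1$ is
$$\lambda\int\big(\eta*(\mu\nabla g)\big)\cdot\nabla\psi=\lambda\int(\rho-\Delta\psi)\,\nabla g\cdot\nabla\psi+O(\mathsf H_0).$$
The term with $\rho$ equals $e^2\sum_j(\eta*g)(x_j)=e^2Y+O(\mathsf H_0)$. After integration by parts, the term with $\Delta\psi$ is bounded by $C\int|\nabla^2g||\nabla\psi|^2$. This proves (11.2).

Let $\dot Y=i[H,Y]=-i(2\nabla Y\cdot\nabla+\Delta Y)$ and $\omega_p=\sqrt2\,e$. For a smooth function $u$ on $\mathbb T^N$,
$$i[H,i[H,u]]=4\nabla^*(\nabla^2u)\nabla-\Delta^2u-2\nabla u\cdot\nabla W. \tag{11.3}$$
Hence $\mathcal R=i[H,\dot Y]+\omega_p^2Y$ satisfies $\pm\mathcal R\le C\mathsf H$.

**Step 3: the law of $Y$.** Fix $t,\sigma\in\mathbb R$. In this step constants may depend on both. Set
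$$Z_\tau=\frac{\sigma}{\sqrt L}\Big(\cos(\omega_p(t-\tau))\,Y+\frac{\sin(\omega_p(t-\tau))}{\omega_p}\,\dot Y\Big).$$
Duhamel's formula gives
$$\frac d{d\tau}\langle e^{iZ_\tau}\rangle_\tau=\frac{i\sigma\sin(\omega_p(t-\tau))}{\omega_p\sqrt L}\int_0^1\big\langle e^{-isZ_\tau}\Psi_\tau,\mathcal R\,e^{i(1-s)Z_\tau}\Psi_\tau\big\rangle\,ds.$$

For large $L$ and $|s|\le1$, the operator $e^{isZ_\tau}$ moves each particle by a diffeomorphism with bi-Lipschitz constant at most $2$ and displacement at most $\mathfrak g^2$. It also multiplies by one-particle factors with bounded logarithmic gradient. The kinetic, number and pair terms in (11.1) therefore remain bounded in the transformed states.

The change in $\eta*\mu$ is the divergence of a vector field bounded by $C\mathfrak g^2N_x$. So the squared $L^2$ norm of the change in $\nabla\psi$ is at most $C\int\mathfrak g^4N_x^2$, which has bounded expectation. Thus $\mathsf H$ has expectation $O(\log L)$ in the transformed states, and
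$$\langle e^{i\sigma Y/\sqrt L}\rangle_t=\langle e^{iZ_0}\rangle_0+O(L^{-1/2}\log L).$$

Write $Z_0=\sum_j\mathsf z_j$. On the constant function $1$,
$$(1,\mathsf z1)=0,\qquad \|\mathsf z1\|_2^2=\sigma^2\cos^2(\omega_pt)\frac{\|g\|_2^2}L+O(L^{-1}),\qquad \|\mathsf z^21\|_2=O(L^{-1}).$$
Consequently
$$\langle e^{iZ_0}\rangle_0=\Big(1-\frac{\|\mathsf z1\|_2^2+O(L^{-1})}{2M}\Big)^N.$$
So, in the state $\Psi_t$, the variable $Y/\sqrt L$ converges in law to a centered Gaussian. It is nondegenerate whenever $\cos(\omega_pt)\ne0$.

**Step 4: a current estimate.** Put $s_0=L^{3/5}$ and $\vartheta=s_0^2/(s_0^2+Y^2)$. Apply (11.3) to $u=F(Y)$ with $F(Y)=\sqrt{s_0^2+Y^2}$. Then $|F'|\le1$, $F''=s_0^{-1}\vartheta^{3/2}$, and
$$\nabla^2u=F''\,\nabla Y\otimes\nabla Y+F'\nabla^2Y,\qquad |\Delta^2u|\le C\Big(1+\sum_j\mathfrak g(x_j)^3\Big)^2.$$
Since $Y$ is a line integral of $\lambda\,\eta*\nabla\psi$, (11.1) gives $\langle|Y|\rangle_t\le CL$. With (11.2) we obtain
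$$4\big\|\sqrt{F''}\,\nabla Y\cdot\nabla\Psi_t\big\|^2\le d_t^2\langle u\rangle_t+CL,\qquad 0\le\langle u\rangle_t\le CL.$$
Integrating against a smooth time cutoff yields
$$\int_{-1}^{t_0+1}\|\vartheta\,\nabla Y\cdot\nabla\Psi_t\|^2dt\le Cs_0L=CL^{8/5}. \tag{11.4}$$

**Step 5: loss of phase coherence.** Let $O=\sum_jo_j$, where $o=|\eta(\cdot-y')\rangle\langle\eta(\cdot-y)|$. By (11.1), $\|O^*\Psi_t\|\le C$, uniformly in $y,y'$.

On the unit ball around $y$, the function $\sum_{k\ge2}\big(G(\cdot-x_k)-G_1(y-x_k)\big)$ has $L^2$ norm at most $C(1+N_y+\|\nabla\psi\|_{L^2(B_y)})$. This holds for every position of $x_1$, and likewise around $y'$. At fixed $X$, the operator $[H,o_1]-o_1Y$ therefore acts on $L^2(B_y\cup B_{y'})$ with norm at most
$$C\big(1+N_y+N_{y'}+\|\nabla\psi\|_{L^2(B_y\cup B_{y'})}\big).$$
Summing over the particles and using (11.1), we get
$$|\langle([H,O]-OY)\,u(Y)\rangle_t|\le C\|u\|_\infty. \tag{11.5}$$

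Put $\tau_0=L^{-9/20}$ and $u_\tau=\vartheta e^{i\tau Y}$ for $0\le\tau\le\tau_0$. Since $s_0^{-1}\le\tau_0$,
$$\|[H,u_\tau]\Psi_t\|\le C\tau_0\big(\|\vartheta\nabla Y\cdot\nabla\Psi_t\|+\log L\big).$$
Integrate the derivative of $s\mapsto\langle Ou_{\tau-s}\rangle_{t+s}$ over $[0,\tau]$. By (11.4) and (11.5),
$$\big\|\langle O\vartheta\rangle_{t+\tau}-\langle O\vartheta e^{i\tau Y}\rangle_t\big\|_{L^2([-1,t_0],dt)}\le C(\tau_0+\tau_0^2L^{4/5})\le CL^{-1/10}. \tag{11.6}$$

Let $\pi_t$ be the law of $Y$ in $\Psi_t$. The function $\tau\mapsto\langle O\vartheta e^{i\tau Y}\rangle_t$ is the Fourier transform of a measure whose density with respect to $\pi_t$ is bounded in $L^2(\pi_t)$. Hence
$$\frac1{\tau_0}\int_0^{\tau_0}|\langle O\vartheta e^{i\tau Y}\rangle_t|^2d\tau\le C\Big(\int\!\!\int\min\Big(1,\frac2{\tau_0|s-s'|}\Big)^2\pi_t(ds)\pi_t(ds')\Big)^{1/2}.$$
Since $\tau_0\sqrt L\to\infty$, Step 3 shows that this tends to zero for almost every $t$. Since $s_0/\sqrt L\to\infty$, it also gives $\|(1-\vartheta)\Psi_t\|\to0$. Averaging (11.6) over $\tau$ and using dominated convergence, we obtain
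$$\int_0^{t_0}|\langle O\rangle_t|^2dt\longrightarrow0.$$
By dominated convergence again, this remains true after averaging over $\hat y,\hat y'$.

The operator $\gamma_t/M$ is diagonal in plane waves, with eigenvalues $\lambda_t(k)$. By Parseval's identity, the average of $|\langle O\rangle_t|^2$ over $\hat y,\hat y'$ equals $\rho^2\sum_k\lambda_t(k)^2\eta^\sharp(k)^4$. Thus, for every $k_0$, $\max_{|k|\le k_0}\lambda_t(k)\to0$ in $L^2(0,t_0)$. For $|k|>k_0$, the kinetic energy bound gives $\lambda_t(k)\le C/k_0^2$. Letting $k_0\to\infty$ proves the theorem. ∎
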